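\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathbb W}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Exact heat kernel asymptotics at Martinet abnormal minimizers and irrational exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a factor $1+o(1)$, the small-time heat kernel between the endpoints of a unique, regular abnormal minimizer in an arbitrary three-dimensional sub-Riemannian manifold. The minimizer may be strictly abnormal, and neither symmetry nor analyticity is assumed. The answer is a Laplace integral of Molchanov type over the position of a single loop of size $\sqrt t$. From it we compute the power of $t$ in front of the exponential. In contrast with the strongly normal case, this power can vary continuously with the endpoints, and so be irrational, on a real-analytic manifold.
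\end{abstract}
\maketitle

\section{Introduction}

The flat Martinet structure is defined on $\R^3$ by the orthonormal frame
\begin{equation}\label{flat}
X_1=\partial_x,\qquad X_2=\partial_y+x^2\partial_z .
\end{equation}
It is the basic example of a sub-Riemannian manifold with a rigid abnormal minimizer, namely the $y$-axis. This curve persists when the distribution is perturbed. For most metrics it does not solve the geodesic equation, and yet its short arcs minimize length \cite{Mont,LS}. The purpose of this paper is to find the small-time behavior of the heat kernel $p_t$ along such curves.

L\'eandre's formula $4t\log p_t\to-d^2$ holds at every pair of points \cite{Lea}. The general results that give an asymptotic equivalent of $p_t$ all exclude abnormal minimizers. Off the cut locus of an $n$-dimensional manifold, the factor in front of $e^{-d^2/4t}$ is a multiple of $t^{-n/2}$ \cite{BA}. Barilari, Boscain and Neel \cite{BBN1,BBN2} adapted Molchanov's method \cite{Mol} to the cut locus, and showed that a clean $r$-dimensional family of strongly normal minimizers gives $t^{-(n+r)/2}$. Complete and uniform expansions are in \cite{IT,NS}. In this theory the exponent comes from a finite-dimensional Laplace integral, and it is rational whenever the phase is analytic.

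The abnormal case was left open in \cite{BBN1}. Precise results are available for some structures of step two, through a product decomposition as in \cite{BBN2} or an explicit integral as in \cite{LMZ}. In step three the Fourier transform leads to the quartic oscillator \cite{BGR}, which has no explicit kernel. It is known that the diffusion bridge concentrates on a unique minimizer even if it is abnormal \cite{BN}, and that Martinet curves are visible in the spectrum \cite{Mont2}. To our knowledge, no asymptotic equivalent of $p_t$ has appeared for a strictly abnormal minimizer, or even for the $y$-axis of \eqref{flat}.

\subsection{Structure of the paper}
The general formula is Theorem \ref{t-main}. We first describe the exponents that it produces. Section \ref{s:bd} contains the definitions, a normal form and some resolvent estimates. Theorem \ref{t-main} is stated and proved in Section \ref{s:heat}, and the exponents are computed in Section \ref{s:exp}. Section \ref{s:osc} compares the flat case with a formal computation.

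\subsection{Description of the results}
Let $M$ be a complete three-dimensional sub-Riemannian manifold with a smooth volume, and let $p_t$ be the kernel of $\partial_tu=\Delta u$. Our standing hypothesis is the following.

\medskip
\noindent\textbf{(H)} \emph{The points $q_0\ne q_1$ are joined by a unique arclength minimizer $\gamma:[0,L]\to M$, and $\gamma$ is a regular abnormal curve.}
\medskip

Regularity is recalled in Definition \ref{d:reg}. Every short arc of a regular abnormal curve satisfies (H), see \cite{LS}. Let $p(s)$ be the abnormal covector along $\gamma$, and let $X_1,X_2$ be an orthonormal frame with $X_2=\dot\gamma$ along $\gamma$. Set
\[
\beta(s)=\big|\langle p(s),[X_1,[X_1,X_2]]\rangle\big|^{1/2},\qquad \beta_*=\max_{[0,L]}\beta,\qquad I=\int_0^L\beta(s)\,ds .
\]
The function $\beta$ is smooth and positive. It is defined up to a constant factor, which cancels in the results below.

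\begin{theorem}[Asymptotics of the heat kernel]\label{t-heat}
Assume \textup{(H)}. Suppose that $\beta$ is constant, or that all zeros of $\beta-\beta_*$ in $[0,L]$ have finite order. Then there is $C>0$ such that, as $t\to0$,
\[
p_t(q_0,q_1)=\frac{C+o(1)}{t^{\alpha}}\exp\left(-\frac{L^2}{4t}-\sqrt{\frac{8LI}{3\beta_*\,t}}\right),
\]
where
\begin{itemize}
\item[(i)] if $\beta$ is constant, then $\alpha=\frac{15}4$;
\item[(ii)] if the largest order of a zero of $\beta-\beta_*$ is $j\ge2$, then $\alpha=\frac{15}4-\frac1{2j}$;
\item[(iii)] if all zeros are simple, and hence are endpoints of $[0,L]$, then
\[
\alpha=\frac{13}4-\frac{I}{8\beta_*^2}\,\min\big\{|\beta'(s)|:\beta(s)=\beta_*\big\}.
\]
\end{itemize}
\end{theorem}

The assumption on $\beta$ is automatic for real-analytic structures, and Theorem \ref{t-main} does not need it. Case (iii) is the typical one, since it covers every arc on which $\beta'\ne0$.

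\begin{corollary}[Examples]\label{c-ex}
Let $q_0=0$ and $q_1=(0,L,0)$ in $\R^3$, with $L>0$ and any smooth volume.
\begin{itemize}
\item[(a)] For the frame \eqref{flat},
\[
p_t(q_0,q_1)\sim C\,t^{-15/4}\exp\Big(-\frac{L^2}{4t}-L\sqrt{\frac8{3t}}\Big).
\]
For small $L$ the same holds for the frame $\partial_x$, $(1-x)\partial_y+x^2\partial_z$ of \cite{LS}, where $\gamma$ is strictly abnormal.
\item[(b)] For the analytic frame $e^y\partial_x$, $\partial_y+x^2\partial_z$, the exponent is $\alpha=(25+e^{-L})/8$. It is irrational for all but countably many $L$.
\end{itemize}
\end{corollary}

The proof follows this picture. Since $\dot z=x^2\dot y$, every fluctuation around $\gamma$ increases $z$. To end at $z=0$ the path has to run backwards once, and it does so along a loop of size $\sqrt t$. The position of the loop plays the role of the parameter of the family of minimizers in \cite{BBN2}, and the loop prefers the maxima of $\beta$. When the maximum is at an endpoint, the pinning of the path keeps the loop at a distance of order $\sqrt t\log(1/t)$ from it. This produces the exponent in (iii).

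\begin{remark}
The loop is Euler's soliton. Its minimality is known in the Engel group and in related spaces \cite{AS,BD}. It is also the trajectory behind the Bender--Wu formula for the quartic oscillator \cite{BW}. The closest Riemannian analogue of Theorem \ref{t-heat} concerns shortest paths along an obstacle, where a different mechanism gives a term of order $t^{-1/3}$ in the exponential \cite{IK,Hsu}. We do not evaluate the constant $C$, and the proof is specific to dimension three.
\end{remark}

\section{Basic definitions}\label{s:bd}

We write $\D$ for the distribution, which is bracket generating of rank two, $d$ for the distance and $\mu$ for the volume. We refer to \cite{ABB} for background. The letters $c,C,N$ denote positive constants that may change from line to line.

\begin{definition}\label{d:reg}
An arclength curve with $\dot\gamma=u_1X_1+u_2X_2$ is \emph{abnormal} if it has a nowhere zero lift $p(s)\in T^*M$ that annihilates $\D$ and solves Hamilton's equations for $\sum u_i(s)\langle p,X_i\rangle$. Such a lift also annihilates $[X_1,X_2]$ and $\sum u_i[X_i,[X_1,X_2]]$. The curve is \emph{regular} if at no time does $p(s)$ annihilate all brackets of length three.

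A pair of distinct points is \emph{good} if they are joined by a unique minimizer, which has no abnormal subarc and along which they are not conjugate.
\end{definition}

Good pairs form an open set on which $d$ is smooth. Two distinct interior points of a minimizer without abnormal subarcs form a good pair \cite{ABB}.

\begin{lemma}\label{l:nf}
Under \textup{(H)} there are coordinates near $\gamma$ in which $\gamma(s)=(0,s,0)$ and $\D$ is spanned by $V_1=\partial_x$, $V_2=\partial_y+x^2\partial_z$. In this frame the inverse metric satisfies $g^{12}=0$ and $g^{22}=1$ on $\{x=0\}$. With $p=dz/2$ we have $g^{11}(0,s,0)=\beta(s)^2$.
\end{lemma}

\begin{proof}
By regularity, the set $\Sigma$ where $[X_1,X_2]\in\D$ is, near $\gamma$, a smooth surface transverse to $\D$. The curve $\gamma$ is an embedded integral arc of $\D\cap T\Sigma$. Choose coordinates $(y,z)$ on $\Sigma$ such that $\partial_y$ is a unit section of this line field. Let $\tilde x$ be the flow time from $\Sigma$ of a unit horizontal field that is orthogonal to $\partial_y$ on $\Sigma$. Then $\D=\ker(dz-f\,dy)$, where $f=\partial_{\tilde x}f=0$ and $\partial_{\tilde x}^2f\neq0$ on $\Sigma$. Change the sign of $z$ if necessary, and put $x=\operatorname{sign}(\tilde x)\sqrt f$. Finally, $\langle dz,[X_1,[X_1,X_2]]\rangle=\pm2g^{11}$ along $\gamma$.
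\end{proof}

Write $\mu=w\,dx\,dy\,dz$. Extend $\beta$ to a smooth positive function on $\R$, constant outside a compact set, and let $g_*=\operatorname{diag}(\beta(y)^2,1)$. Take a cutoff $\chi$ equal to $1$ near $\gamma$, and put $\tilde g=g_*+\chi((g^{ij})-g_*)$ and $\tilde w=1+\chi(w-1)$. Take $\psi\in C_c^\infty(\R)$ with $\psi(z)=z$ near $0$. For $\theta\in[0,1]$, let $M_\theta$ be $\R^3$ with the frame $V_1,V_2$ and with inverse metric and density
\[
\tilde g(x,y,\theta\psi(z)),\qquad \tilde w(x,y,\theta\psi(z)).
\]
Thus $M_1$ agrees with $M$ near $\gamma$, and $M_0$ is invariant under translations in $z$.

\begin{lemma}\label{l:excess}
If the support of $\chi$ is close enough to $\gamma$, then in every $M_\theta$
\[
e(q):=d(q_0,q)+d(q,q_1)-L\ \ge\ c\min\big\{1,\ |x|+|z|^{1/3}+\dist(y,[0,L])\big\},\qquad q=(x,y,z).
\]
\end{lemma}

\begin{proof}
Consider a horizontal curve from $q_0$ to $q_1$ through $q$, of length $\ell\le L+1$. Let $r$ be the maximum of $|x|$ on it. The case $r=0$ is clear, so let $r>0$. For $\epsilon\in\{\frac12,1\}$ and small $c$, the covector $(1-\epsilon x^2/r^2)\,dy\pm c(|x|/r)\,dx$ has squared norm at most
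\[
1-\frac{x^2}{4r^2}+C|x|\le1+C^2r^2 .
\]
Integrate it along the curve, with the sign of $dx$, using one value of $\epsilon$ before $q$ and the other after $q$. Since $x^2dy=dz$, the better of the two orders gives
\[
(1+Cr^2)\,\ell\ge L+cr+|z(q)|/(2r^2).
\]
Also $(1+Cr)\ell\ge\int|dy|\ge L+2\dist(y(q),[0,L])$. These inequalities give the claim if $r\le r_0$, where $r_0>0$ does not depend on $\chi$. If $r>r_0$, the length for $g_*$ is at least $(L^2+cr_0^2)^{1/2}$. Shrinking the support of $\chi$ makes the ratio of the two lengths as close to $1$ as we wish.
\end{proof}

\subsection{The sub-Laplacian and its resolvent}
The sub-Laplacian is $\Delta=\operatorname{div}_\mu\nabla$, which is $w^{-1}\sum V_i\,wg^{ij}V_j$ in the coordinates above. Let $\xi_t$ be its diffusion. We work with
\[
R_m(q,q')=\int_0^\infty e^{-m^2t}p_t(q,q')\,dt,\qquad m\to\infty .
\]
This is the total mass of the measure $\W_{q,q'}=\int_0^\infty e^{-m^2t}p_t(q,q')\,\mathbb P^t_{q,q'}\,dt$ on paths, where $\mathbb P^t_{q,q'}$ is the law of the bridge. Time reversal exchanges $\W_{q,q'}$ and $\W_{q',q}$. On the event that a stopping time $\sigma$ precedes the end of the path, $\W_{q,q'}$ is the law of the diffusion up to $\sigma$, weighted by $e^{-m^2\sigma}$ and followed by $\W_{\xi_\sigma,q'}$.

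We use four known results. All points lie in a fixed compact set.
\begin{itemize}
\item[(R1)] \cite{NSW,Jer,JSC,Stu} Nonnegative solutions of $(m^2-\Delta)u=0$ satisfy the scale-invariant Harnack, H\"older and Caccioppoli inequalities on balls of radius at most $2/m$. If $r=d(q,q')\le2/m$, then $R_m(q,q')\asymp r^2/\mu(B(q,r))$ and $r^N\le\mu(B(q,r))\le Cr^3$. Also $p_t\le C(1+t^{-N})$. The constants are uniform over uniformly equivalent metrics and volumes on a fixed distribution.
\item[(R2)] \cite{BA,NS} Uniformly on compact sets of good pairs, $p_t=t^{-3/2}e^{-d^2/4t}(c_0+O(t))$, with $c_0$ smooth and positive. The expansion can be differentiated in either point.
\item[(R3)] \cite{CHT} Consider a smooth compact family of operators $\sum Y_i^2+Y_0+f$, each satisfying H\"ormander's condition, with $Y_0$ allowed in the brackets. The interior $C^1$ norm of a solution of the homogeneous equation is bounded by its $L^1$ norm, uniformly over the family.
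\item[(R4)] \cite{Mel,Sik} The kernel of $\cos(r\sqrt{-\Delta})$ at $(q,q')$ vanishes for $|r|<d(q,q')$.
\end{itemize}

\begin{lemma}\label{l:agmon}
For large $m$ we have $R_m(q,q')\le m^Ne^{-md(q,q')}$ whenever $d(q,q')\ge1/m$. If $\sigma$ is the hitting time of a compact set $\Pi$, then
\[
\E_q\big[e^{-m^2\sigma-md(\xi_\sigma,q')}\big]\le m^N\exp\Big(-m\min_\Pi\big(d(q,\cdot)+d(\cdot,q')\big)\Big).
\]
If $d(\Pi,q')\ge1/m$, the same bound holds for the $\W_{q,q'}$-measure of the paths that meet $\Pi$.
\end{lemma}

\begin{proof}
If $\phi$ is bounded and $(m-1)$-Lipschitz, integration by parts gives Agmon's bound $\|e^\phi(m^2-\Delta)^{-1}e^{-\phi}\|_{L^2\to L^2}\le1$. Harnack's inequality in both variables turns this into the first claim. Next cover $\Pi$ by $m^N$ balls $B(p,1/m)$. Since $e^{-m^2t}R_m(\xi_t,p)$ is a supermartingale, (R1) gives
\[
\E_q[e^{-m^2\sigma};\ \xi_\sigma\in B(p,1/m)]\le\min\{1,CR_m(q,p)\}\le m^Ne^{-md(q,p)}.
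\]
Summing gives the second claim. The third follows from the first two and the Markov property.
\end{proof}

\begin{lemma}\label{l:stab}
Let $(g^{ij},w)$ depend smoothly on $\theta\in[0,1]$, with $\theta$-derivatives bounded by a compactly supported function $\epsilon$. Put $\bar\epsilon(p)=\sup_{B(p,1/m)}\epsilon$. If $d(q,q')\ge c$, then
\[
|\partial_\theta R_m(q,q')|\le Cm^2\int\bar\epsilon(p)R_m(q,p)R_m(p,q')\,\mu(dp)+C\big(\bar\epsilon(q)+\bar\epsilon(q')\big)R_m(q,q').
\]
Here $C$ depends only on the constants in \textup{(R1)} and on upper and lower bounds for $(g^{ij})$ and $w$.
\end{lemma}

\begin{proof}
Let $u=R_m(q,\cdot)$ and $u'=R_m(\cdot,q')$. By the resolvent identity, the left side is at most $C\int\epsilon\,(|\nabla u||\nabla u'|+m^2uu')\,d\mu$. At distance at least $1/m$ from both poles, use a covering of bounded overlap by balls $B$ of radius $1/(10m)$. The Caccioppoli and Harnack inequalities give $\int_B|\nabla u||\nabla u'|\le Cm^2\int_Buu'$.

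On a dyadic annulus of radius $r\le1/m$ around $q$, (R1) gives, for some $\delta>0$,
\[
\|\nabla u\|_{L^2}\le Cr\,\mu(B(q,r))^{-1/2},\qquad \|\nabla u'\|_{L^2}\le Cr^{-1}(mr)^\delta u'(q)\,\mu(B(q,r))^{1/2}.
\]
So the annulus contributes at most $C\bar\epsilon(q)(mr)^\delta u'(q)$, and these bounds can be summed. The other pole is treated in the same way.
\end{proof}

\section{Small time asymptotics of the heat kernel}\label{s:heat}

\begin{theorem}\label{t-main}
Assume \textup{(H)}, and set
\[
\kappa(s)=\sqrt{\frac{8LI}{3\beta(s)}},\qquad \omega_0=\frac{16L}{3\kappa(0)},\qquad\omega_1=\frac{16L}{3\kappa(L)}.
\]
There are a continuous function $A>0$ on $[0,L]$ and constants $b_0,b_1>0$ such that, as $t\to0$,
\[
p_t(q_0,q_1)\sim\frac{e^{-L^2/4t}}{t^{15/4}}\int_0^LA(s)\exp\left(-\frac{\kappa(s)+b_0e^{-\omega_0s/\sqrt t}+b_1e^{-\omega_1(L-s)/\sqrt t}}{\sqrt t}\right)ds .
\]
\end{theorem}

We first prove the corresponding formula for $R_m$, with $m=h^{-2}$. Molchanov's method cuts a path at its midpoint. We cut it instead at its first and last visits to the two surfaces $|x|=ah$. Put
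\begin{equation}\label{k}
k(s)=\min_{\rho>0}\Big(\frac I\rho+\frac{4\rho}{3\beta(s)}\Big)=4\sqrt{\frac I{3\beta(s)}},\qquad k_*=\min_{[0,L]}k .
\end{equation}
The minimum in $\rho$ is nondegenerate and is attained only at $\rho_s=\frac12\sqrt{3I\beta(s)}$. Fix $a>0$ with
\[
3a<\min_{[0,L]}\rho_s,\qquad I/(3a)>k_* .
\]
A quantity is \emph{negligible} if it is $O(e^{-L/h^2-(k_*+c)/h})$ for some $c>0$.

\subsection{Reduction to a structure with a symmetry}

\begin{lemma}\label{l:red}
For $m=h^{-2}$, the values of $R_m(q_0,q_1)$ in $M$ and in $M_0$ agree up to a factor $1+O(h)$ and a negligible term.
\end{lemma}

\begin{proof}
The structures $M$ and $M_1$ agree in a neighborhood of $\gamma$. On its boundary $e\ge c$ in both, by (H) and Lemma \ref{l:excess}. By Lemma \ref{l:agmon}, the two resolvents differ by $O(e^{-(L+c/2)m})$.

Apply Lemma \ref{l:stab} to $M_\theta$, with $\epsilon\le C|z|$. For large $K$ the region $e>Kh$ gives a negligible term, by Lemma \ref{l:agmon}. Where $e\le Kh$ we have $\bar\epsilon\le Ch^3$, by Lemma \ref{l:excess}. Splitting the time integral at $t=2L/m$, we get
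\[
\int R_m(q_0,p)R_m(p,q_1)\,\mu(dp)=\int_0^\infty te^{-m^2t}p_t(q_0,q_1)\,dt\le\frac{2L}mR_m(q_0,q_1)+m^Ne^{-2Lm}.
\]
Hence $|\partial_\theta R_m|\le ChR_m$ up to a negligible term. Gronwall's lemma concludes the proof.
\end{proof}

We now work in $M_0$ and replace $(x,y,z)$ by $(hx,hy,h^3z)$, keeping the same names. The fields $V_1,V_2$ keep their form, the coefficients $g^{ij},w$ are evaluated at $(hx,hy)$, and $q_1=(0,L/h,0)$. Until Section \ref{s:taub}, the symbols $\Delta$, $\xi$ and $\W$ refer to this rescaled structure with parameter $1/h$. We write $G$ for the kernel of $(h^{-2}-\Delta)^{-1}$. The resolvent of $M_0$ is
\begin{equation}\label{scale}
R_{h^{-2}}(q_0,q_1)=h^{-3}G(q_0,q_1).
\end{equation}
The rescaled metrics are uniformly equivalent to \eqref{flat}. So Lemmas \ref{l:agmon} and \ref{l:stab} hold uniformly on all $y$-translates of a bounded set.

\subsection{The loop}
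Translate $y=s/h$ to the origin. As $h\to0$, the operator $\Delta$ tends to the flat operator $\beta(s)^2V_1^2+V_2^2$, whose distance we call $d_s$. For $\rho>0$ and $|x|\le\rho$ we always write
\[
\lam=\frac2{\rho^2},\qquad F(x)=1-\lam x^2,\qquad S(x)=S_\rho(x)=\frac{2\rho}3\Big(1-\big(1-x^2/\rho^2\big)^{3/2}\Big).
\]
Then $S'^2+F^2=1$, $S''(0)=2/\rho$ and $S(\rho)=2\rho/3$. With $\beta=\beta(s)$, the horizontal curve
\[
x(t)=\rho/\cosh(2\beta t/\rho),\qquad \dot y=F(x)
\]
is an arclength normal geodesic of $d_s$, with conserved momenta $(p_y,p_z)=(1,-\lam)$. For $\rho>a$ we call its part in $\{x\ge a\}$ the \emph{loop of height $\rho$}. Set
\[
B(\lam)=\frac2\beta\big(S_\rho(\rho)-S_\rho(a)\big),\qquad D(v,\zeta)=d_s\big((a,0,0),(a,v,\zeta)\big)-v .
\]

\begin{lemma}\label{l:loop}
\textup{(i)} A horizontal curve from $(a,0,0)$ to $(a,v,\zeta)$ with $\max|x|=\rho$ has length at least $v-\lam\zeta+B(\lam)$. Equality holds only for the loop of height $\rho$, possibly with a segment $x=\rho$, $\dot y=-1$ inserted at its top.

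\textup{(ii)} Along the loop of height $\rho$ the increment of $z$ is $B'(\lam)$, and its endpoints form a good pair. At the corresponding $(v,\zeta)$, the gradient of $D$ is $(0,-\lam)$ and the Hessian of $D$ is invertible.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz the length is at least $\int F\,dy+\beta^{-1}\int|S'||dx|$, and $\int F\,dy=v-\lam\zeta$. This proves (i). Differentiating $B=\frac2\beta\int_a^\rho\sqrt{1-F^2}\,dx$ gives $B'=\int x^2dy$ along the loop.

To prove minimality, apply these facts with a small $a_1$ in place of $a$, and fix the endpoints of the loop of height $\rho$. As a function of the height $r\ge a_1$ of a competitor, the bound in (i) has a critical point at $r=\rho$. After subtracting $v$, it tends in $C^2_{\rm loc}(0,\infty)$, as $a_1\to0$, to the strictly convex function
\[
\frac{2\rho^3}{3\beta r^2}+\frac{4r}{3\beta}.
\]
It is also uniformly large for small and for large $r$, because $0\le S_r(a_1)\le a_1$. So for small $a_1$ its global minimum is at $r=\rho$. Thus every arc of the geodesic minimizes. The geodesic lies in the contact region $x>0$, so the endpoints of the loop form a good pair.

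Near these endpoints, $\nabla D=(p_y-1,p_z)$ in terms of the momenta of the minimizer. Conversely, $(p_y,p_z)$ determines smoothly the arclength geodesic that leaves $(a,0,0)$ with $\dot x>0$. It also determines smoothly the transversal return of this geodesic to $x=a$. So $\nabla D$ has a smooth left inverse.
\end{proof}

The rescaled structure differs from the flat one by $O(h)$. This changes $G$ by a factor of order one, which has a limit.

\begin{lemma}\label{l:mid}
In the translated coordinates, and locally uniformly in $s$ and in pairs $(q,q')$ that are good for $d_s$,
\[
G(q,q')=\big(c(s,q,q')+o(1)\big)e^{-d_s(q,q')/h},
\]
where $c$ is continuous and positive.
\end{lemma}

\begin{proof}
Let $m=1/h$, and let $R^0_m$ be the flat resolvent. The flat structures are linear images of one another. So (R2) and Laplace's method give the claim for $R_m^0$, uniformly in $s$. They also give $m^{-|\nu|}\partial^\nu R^0_m/R^0_m\to(-\partial d_s)^\nu$ for each multi-index $\nu$.

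By Lemma \ref{l:agmon} we may cut off the perturbation outside a large compact set, with error $O(e^{-m(d_s(q,q')+c)})$. Next multiply it by a cutoff that vanishes on $B(q',\delta)$ and equals $1$ outside $B(q',2\delta)$. Call the new operator $\Delta'$ and its resolvent $R'_m$. Along the linear interpolation between the two structures,
\[
\int_{B(q',3\delta)}R_m(q,p)R_m(p,q')\,\mu(dp)\le\frac{10\delta}mR_m(q,q')+m^Ne^{-m(d_s(q,q')+\delta)}.
\]
To see this, split the time integral defining $R_m(p,q')$ at $10\delta/m$. Use the semigroup property on the first part and Lemma \ref{l:agmon} on the second. By Lemma \ref{l:stab}, $G=e^{O(\delta)}R'_m$ at $(q,q')$, up to an exponentially smaller term.

We have $\Delta'=\Delta^0+h\mathcal P+O(h^2)$, where $\Delta^0$ is the flat operator and $\mathcal P$ has order two. Let $\varsigma$ be the quadratic form of the second-order coefficients of $\mathcal P$, evaluated on the differential of $d_s(\cdot,q')$. In a thin neighborhood $U$ of the minimizer, define $f$ by integrating $\varsigma/2$ along the minimizers from $q'$. Then $f$ is smooth, $f=0$ on $B(q',\delta)$, and $2\langle\nabla d_s,\nabla f\rangle=\varsigma$. For fixed $\eta>0$ the functions $u_\pm=e^fR^0_{m\mp\eta}(\cdot,q')$ therefore satisfy
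\[
(m^2-\Delta')u_\pm=\delta_{q'}+(\pm2\eta+o(1))\,m\,u_\pm\quad\text{in }U.
\]
Green's formula gives $u_-(q)\le R_m'(q,q')\le u_+(q)$, up to boundary terms. These are $O(e^{-m(d_s(q,q')+c)})$ by Lemma \ref{l:agmon}. Letting $\eta\to0$, we get $R'_m(q,q')\sim e^{f(q)}R^0_m(q,q')$. As $\delta\to0$, $f(q)$ converges uniformly to the same integral without the cutoff.
\end{proof}

\subsection{The hitting measures}
Let $\sigma$ be the hitting time of $\{|x|=a\}$, and define measures $H_0,H_1$ by $H_j(f)=\E_{q_j}[e^{-\sigma/h^2}f(\xi_\sigma)]$. Consider under $\W_{q_0,q_1}$ the first and last points $q,q'$ of a path on $\{|x|=a\}$. By the Markov property and time reversal, their joint distribution is
\begin{equation}\label{molch}
H_0(dq)\,G(q,q')\,H_1(dq').
\end{equation}
On the plane $x=a$, write $H_j=H_j(y;dz)\,dy$. Put
\[
I_0(s)=\int_0^s\beta,\qquad I_1(s)=\int_s^L\beta,\qquad W_j(\lam,s)=\frac{I_j(s)}\rho+\frac{S_\rho(a)}{\beta(s)} .
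\]

\begin{proposition}\label{p:hit}
Fix $K$ and $N$. Let $\rho$ range in a compact subset of $[2a,\infty)$, let $-K\le y\le L/h+K$, and put $s=hy$. Then, uniformly,
\begin{align*}
\int e^{-\lam z/h}H_0(y;dz)&=h^{-1/2}e^{-(y+W_0)/h}\big(c_0e^{-\Theta_0}+o(1)(1+\Theta_0)^{-N}\big),\\
\int e^{\lam z/h}H_1(y;dz)&=h^{-1/2}e^{-(L/h-y+W_1)/h}\big(c_1e^{-\Theta_1}+o(1)(1+\Theta_1)^{-N}\big),
\end{align*}
where
\[
\Theta_j=\vartheta_j(\lam)\,h^{-1}e^{-4I_j(s)/(\rho h)},
\]
and $c_j(\lam,s)$, $\vartheta_j(\lam)$ are smooth and positive. The same holds on $x=-a$, with the same $\vartheta_j$.
\end{proposition}

\begin{proof}
The change of variables $(y,z)\mapsto(L/h-y,-z)$ exchanges the two formulas, so we prove the first. Let $\Delta_\lam$ be the elliptic operator in $(x,y)$ obtained by replacing $\partial_z$ with $\lam/h$. The weight $e^{-\lam z/h}$ turns the projected diffusion into the Feynman--Kac semigroup of $\Delta_{-\lam}$, whose adjoint for $w\,dx\,dy$ is $\Delta_\lam$. So the integral in question is the Poisson kernel
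\begin{equation}\label{poisson}
-\big(wg^{11}\partial_xu\big)(a,y).
\end{equation}
Here $u$ is the minimal Dirichlet Green function of $h^{-2}-\Delta_\lam$ in the strip $|x|<a$, with pole at the origin. This identity follows by exhausting the strip, once we know that $u$ is finite, which is shown in Step 2. Note that $F\ge\frac12$ in the strip.

\smallskip\noindent\emph{Step 1: an approximate solution.}
Let $\Psi=e^{-\Phi/h}$, with $\Phi=y+\phi_0+h\phi_1+h^2\phi_2$. The $\phi_i$ are functions of $(x,s)$, and
\[
\phi_0=I_0(s)/\rho+S(x)/\beta(s).
\]
With $P=(\partial_x\Phi,\partial_y\Phi-\lam x^2)$ and summation over $i,j$,
\[
\Psi^{-1}(h^2\Delta_\lam-1)\Psi=g^{ij}P_iP_j-1-hw^{-1}\partial_i(wg^{ij}P_j).
\]
The term of order $0$ in $h$ vanishes. The terms of orders $1$ and $2$ vanish when
\[
2\beta S'\partial_x\phi_1+2F\partial_s\phi_0-\beta S''+xf_1=0,\qquad 2\beta S'\partial_x\phi_2+2F\partial_s\phi_1+f_2=0 .
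\]
Here $f_1$ is a known smooth function, and $f_2$ is determined by $\phi_0$ and $\partial_x\phi_1$. The only zero of $S'$ in the strip is $x=0$, and it is simple. At that zero $2F\partial_s\phi_0=2\beta/\rho=\beta S''$. So the first equation determines a smooth $\partial_x\phi_1$. The second, at $x=0$, determines $\partial_s\phi_1(0,s)$, and it then determines a smooth $\partial_x\phi_2$. Normalize by $\phi_1(0,0)=0$ and $\phi_2(0,s)=0$. We obtain
\[
\tfrac h2\Psi^{-1}(\Delta_\lam-h^{-2})\Psi=\LL+\mathcal V,\qquad \mathcal V=O(h^2),
\]
as operators on the whole strip, where $\mathcal V$ is a function and
\[
\LL=\tfrac h2g^{ij}\partial_i\partial_j-(\beta S'+O(h))\,\partial_x-(F+O(h))\,\partial_y .
\]
All remainders are smooth in $(x,s)$, with bounds of the same order.

Start the $\LL$-diffusion at a point $q$, kill it on $|x|=a$, and weight it by $\exp\int\mathcal V$. Let $\Gamma(q,\cdot)$ be the density of its occupation measure in the variables $(\bar x,y)$, where $\bar x=x/\sqrt h$. Then
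\begin{equation}\label{doob}
u(q)=\frac{\sqrt h}{2w(0)}\,\Psi(q)\,\Gamma(q,0).
\end{equation}
We study this for $q=(a-hr,y_0)$, with $r\ge0$ bounded and $y_0$ in the stated range.

\smallskip\noindent\emph{Step 2: three estimates.}
Let $T_b$ be the first time the process is killed or reaches $y=b$, and let $T=T_{-K-2}$.

First, $\LL e^{\nu y}\le-\frac\nu4e^{\nu y}$ for $0<\nu\le c/h$. Taking $\nu=Ch^2$ shows that the weight up to time $T$ tends to $1$ in every $L^p$. Taking $\nu=1$ shows that, from height $y$, the expected weighted time spent in $\{y\ge-1\}$ is at most $Ce^y$. In particular $u$ is finite. Taking $\nu=c/h$ shows that the part of this time after $T$ is exponentially small.

Second, for small $c$ we have $\LL\cosh(cx/h)\le0$ on $a/2\le|x|\le a$. Elsewhere $\LL\cosh(cx/h)\le Ch^{-1}e^{ca/2h}$. Since $\E T=O(1/h)$, from a starting point $(x,y)$ we get
\begin{equation}\label{kill}
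\mathbb P(\text{killed by time }T)\le Ce^{-c(a-|x|)/h}+Ce^{-ca/3h}.
\end{equation}

Third, let $\chi$ be the smooth odd solution of $S'\chi'=2F\chi/\rho$ with $\chi'(0)=1$. Put
\[
\Omega(y)=\frac{2I_0(hy)}{\rho h},\qquad Z=h^{-1/2}\chi(x)e^{-\Omega(y)} .
\]
The leading drift annihilates $Z$. So $|\LL Z|\le C\sqrt h\,e^{-\Omega}$ and $d\langle Z\rangle\le Ce^{-2\Omega}dt$. We have $\Omega'\ge c$ and $\LL e^{-cy}\ge\frac c4e^{-cy}$. Hence $\int_0^{T_b}e^{-c(y_t-b)}dt$ has bounded expectation from every starting point with $y\ge b$. By Khasminskii's lemma it has bounded moments of all orders. The Burkholder inequality gives
\begin{equation}\label{Z}
\Big\|\sup_{t\le T_b}|Z_t-Z_0|\Big\|_{L^p}\le C_p\,e^{-\Omega(b)},\qquad b\le y_0,
\end{equation}
with $C_p$ independent of $b$.

\smallskip\noindent\emph{Step 3: the density at the origin.}
On the square $Q=\{|\bar x|,|y|\le1\}$ the function $Z$ is bounded. By \eqref{Z}, the probability of entering $Q$ before $T$ is $O((1+Z_0)^{-N})$ for every $N$. By the first estimate of Step 2 and $Z_0=O(h^{-1/2})$, the same bound holds for $\int_Q\Gamma(q,\cdot)$.

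In the variables $(\bar x,y)$, the operator $\LL+\mathcal V$ is smooth in $\sqrt h$, and at $h=0$ it equals
\[
\LL_0=\tfrac12\beta(0)^2\partial_{\bar x}^2-\omega\bar x\,\partial_{\bar x}-\partial_y,\qquad\omega=2\beta(0)/\rho .
\]
The density solves the adjoint equation on $Q$, so (R3) gives
\begin{equation}\label{C1}
\|\Gamma(q,\cdot)\|_{C^1(Q/2)}\le C_N(1+Z_0)^{-N}.
\end{equation}

Now take a sequence $h\to0$ along which $\rho$, $r$, $s=hy_0$ and $Z_0$ have finite limits. Then $y_0\to+\infty$. On the time scale $h$, the process $(a-x)/h$ tends to a Brownian motion with variance $\beta(s)^2$ and drift $\beta(s)S'(a)$. Together with \eqref{kill}, this shows that the probability of surviving until $T_b$ tends to $1-e^{-2rS'(a)/\beta(s)}$, for each fixed $b>1$.

On survival, \eqref{Z} shows that at time $T_b$ we have $\bar x=e^{\omega b}Z_0+O(1)$ in probability. In the limit $h\to0$, the bound on the error is independent of $b$. After $T_b$ the process converges to the $\LL_0$-diffusion, which is an Ornstein--Uhlenbeck process with time $-y$. At height $y$ the initial error has been multiplied by $e^{-\omega(b-y)}$.

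Let $b\to\infty$. We find that $\Gamma(q,\cdot)$ tends weakly on $Q$ to the survival probability times the Gaussian density in $\bar x$ with mean $e^{\omega y}Z_0$ and variance $\beta(0)\rho/4$. By \eqref{C1} it also converges at the origin. Sequences with $Z_0\to\infty$ are covered by \eqref{C1} itself. Thus, uniformly,
\[
\Gamma(q,0)=\frac{1-e^{-2rS'(a)/\beta(s)}}{\sqrt{\pi\beta(0)\rho/2}}\,e^{-\Theta_0}+o(1)(1+\Theta_0)^{-N},\qquad\vartheta_0=\frac{2\chi(a)^2}{\beta(0)\rho}.
\]

\smallskip\noindent\emph{Step 4: the normal derivative.}
As a function of $q$ near $x=a$, $\Gamma(q,0)$ is annihilated by $\LL+\mathcal V$ and vanishes on the boundary. On the space scale $h$ this equation is uniformly elliptic. By the boundary Schauder estimates, the last formula can be differentiated in $r$ at $r=0$. Substituting in \eqref{doob} and \eqref{poisson} proves the proposition.
\end{proof}

\subsection{Localization}
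We show that only paths with a single loop matter.

\begin{lemma}\label{l:loc}
There are $K,K'$ such that, outside a set of negligible $\W_{q_0,q_1}$-measure, every path has the following properties.
\begin{itemize}
\item[(i)] It stays in the box $|x|,|z|\le K$, $-K\le y\le L/h+K$.
\item[(ii)] It reaches $|x|=2a$.
\item[(iii)] Between its first and last visits to $\{|x|=a\}$, the sign of $x$ is constant and $y$ stays within $K'$ of its value at the first visit.
\end{itemize}
\end{lemma}

\begin{proof}
Property (i) follows from Lemmas \ref{l:excess} and \ref{l:agmon} in the original scale. We consider from now on only paths in the box. There $\beta(hy)\le\beta_*+O(h)$.

Call $\Phi$ \emph{admissible} on a region if $|\nabla\Phi|^2+h\Delta\Phi\le1$ there. Then $e^{-t/h^2+\Phi(\xi_t)/h}$ is a supermartingale until the exit from the region. Let $0=\sigma_0\le\dots\le\sigma_n$ be stopping times, with $\sigma_n$ the first visit to $\partial B(q_1,h)$ after $\sigma_{n-1}$. Consider a set of paths which, during each $[\sigma_{i-1},\sigma_i]$, stay where a function $\Phi_i$ is admissible, and for which
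\begin{equation}\label{sum}
\sum_i\big(\Phi_i(\xi_{\sigma_i})-\Phi_i(\xi_{\sigma_{i-1}})\big)\ge L/h+k_*+c .
\end{equation}
This set has negligible measure, by optional stopping and the bound $G(\cdot,q_1)\le h^{-N}$ on $\partial B(q_1,h)$.

Fix $\rho\in[2a,K+1]$ and a small $\eta>0$. Let $T_-=-(1-\eta)S$. Choose a smooth even $T_+$ with $|T_+'|\le(1-\eta)|S'|$, which equals $T_-$ near $0$ and has $T_+'=(1-\eta)S'$ for $|x|\ge\eta$. Then $T_\pm=\pm S+O(\eta)$. Put
\[
\Phi_\pm=y-\lam z+(1-2\eta)I_0(hy)/\rho+T_\pm(x)/\beta(hy).
\]
Since $T_\pm''(0)=-2(1-\eta)/\rho$, we have
\[
|\nabla\Phi_\pm|^2+h\Delta\Phi_\pm-1\le-\eta S'^2-2\eta h\beta/\rho+C_\eta(h|x|+h^2).
\]
On $|x|\le\rho-\eta$ we have $S'^2\ge c_\eta x^2$. So both functions are admissible there when $h$ is small.

For paths with $\max|x|\le2a$, use only $\Phi_-$, with $\rho=3a$. The sum in \eqref{sum} is $L/h+(1-2\eta)I/(3a)+O(h)$. This proves (ii).

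Choose $a'\in(0,a)$ so small that $2S_\rho(a')/\inf\beta\le S_\rho(a)/\beta_*$ for all $\rho\in[2a,K+1]$. Consider paths that visit $|x|=a'$ between two visits to $|x|=a$. Divide them into finitely many classes according to $\max|x|\in[r,r+\eta]$, with $r\ge2a$, and take $\rho=r+2\eta$. On such a path $|x|$ reaches successively the levels $r,a',a$ or the levels $a,a',r$. Use $\Phi_+,\Phi_-,\Phi_+,\Phi_-$ on the four resulting time intervals. Since $S(r)\ge2\rho/3-2\eta$, the sum in \eqref{sum} is at least
\[
\frac Lh+\frac I\rho+\frac{4\rho}{3\beta_*}+\frac{S_\rho(a)}{\beta_*}-C\eta .
\]
By \eqref{k}, these paths are negligible when $\eta$ is small.

It remains to exclude paths that, after first reaching $|x|=a$, stay in $a'\le|x|\le K$ until $y$ has changed by $\pm K'$. Let $c=a'^2/(2K^2)$. On that region both $(1+c)y-z/K^2$ and $0$ are admissible. Use the first for the change $+K'$ and the second for $-K'$. Before and after this time interval, use $\Phi_-$ with $\rho=K+1$, which is $y+O(1)$ in the box. The sum in \eqref{sum} is then at least $L/h+cK'-C$, and a large $K'$ proves (iii).
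\end{proof}

\subsection{The Laplace integral}
The two signs of $x$ are treated in the same way. So let $q=(a,y,z)$ and $q'=(a,y+v,z')$ in \eqref{molch}, and put $s=hy$. By Lemma \ref{l:loc}, we may restrict $(v,z,z')$ to a fixed large compact set, and $s$ to within $O(h)$ of $[0,L]$.

Let $\ell_s(v,z'-z)$ be the least $d_s$-length of a curve from $q$ to $q'$ that meets $|x|=2a$. The shortest such curves satisfy $|x|\le K''$, for some fixed $K''>\max\rho_s$. With maxima taken over $2a\le\rho\le K''$, define
\begin{gather*}
J_0(z)=\max(W_0-\lam z),\qquad J_1(z')=\max(W_1+\lam z'),\\
E_s(v,z,z')=J_0(z)+J_1(z')+\ell_s(v,z'-z)-v .
\end{gather*}
The function $E_s$ takes the place of the hinged energy of \cite{BBN1}. Below, primes on $W_j$ and $B$ are derivatives in $\lam$, and $\lam_s=2/\rho_s^2$. We have $W_j''<0$, because $1/\rho=\sqrt{\lam/2}$ and $S_\rho(a)=\int_0^a\sqrt{1-(1-\lam x^2)^2}\,dx$. Moreover
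\begin{equation}\label{WWB}
W_0+W_1+B=\frac I\rho+\frac{4\rho}{3\beta(s)} .
\end{equation}

\begin{lemma}\label{l:min}
The minimum of $E_s$ is $k(s)$. It is attained at a single point $P_s$, which depends smoothly on $s$ and corresponds to the loop of height $\rho_s$. Near $P_s$ we have $\ell_s-v=D$, and $E_s$ is smooth with positive definite Hessian.
\end{lemma}

\begin{proof}
Let $\rho$ be the height of a curve realizing $\ell_s$. Use this $\rho$ in $J_0$, in $J_1$ and in Lemma \ref{l:loop}(i). We get $E_s\ge W_0+W_1+B\ge k(s)$. Equality forces $\lam=\lam_s$, $z=W_0'$ and $z'=-W_1'$. By \eqref{WWB}, we then have $z'-z=B'(\lam_s)$. A segment inserted at the top of the loop would decrease this increment, so the curve is the loop itself. Conversely, these values give equality. Nearby minimizers also cross $x=2a$, so $\ell_s-v=D$ near $P_s$.

Let $(\dot v,\dot z,\dot z')$ be in the kernel of the Hessian at $P_s$, and put $\dot\zeta=\dot z'-\dot z$. The $v$-equation says that $\nabla^2D\,(\dot v,\dot\zeta)=(0,-\dot\lam)$ for some $\dot\lam$. By Lemma \ref{l:loop}(ii), $(\dot v,\dot\zeta)$ is $\dot\lam$ times the $\lam$-derivative of the endpoint of the loop. In particular $\dot\zeta=B''\dot\lam$. The other two equations give $\dot z=W_0''\dot\lam$ and $\dot z'=-W_1''\dot\lam$. Hence $(W_0+W_1+B)''\dot\lam=0$. The minimum in \eqref{k} is nondegenerate, so $\dot\lam=0$ and the kernel is trivial.
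\end{proof}

\begin{proposition}\label{p:res}
There are a continuous $A>0$ and $b_0,b_1>0$ such that the resolvent of $M$ satisfies
\begin{equation}\label{res}
R_{h^{-2}}(q_0,q_1)\sim h^{-9/2}e^{-L/h^2}\int_0^LA(s)\,e^{-k(s)/h-\Theta(s)}\,ds,
\end{equation}
where
\[
\Theta(s)=\frac{b_0}h\exp\Big(-\frac{32\,s}{3k(0)h}\Big)+\frac{b_1}h\exp\Big(-\frac{32(L-s)}{3k(L)h}\Big).
\]
\end{proposition}

\begin{proof}
By Proposition \ref{p:hit} and Chebyshev's inequality,
\[
H_0(y;[z-\eta,z+\eta])\le Ch^{-1/2}e^{-(y+J_0(z)-C\eta)/h},
\]
and similarly for $H_1$. By Lemma \ref{l:agmon}, the middle pieces allowed by Lemma \ref{l:loc} have $\W_{q,q'}$-measure at most $h^{-N}e^{-\ell_s/h}$. Fix a small $\delta>0$, and cover the range of $(z,z')$ by squares of side $\eta\ll\delta$. Lemma \ref{l:min} shows that the paths with $|(v,z,z')-P_s|>\delta$ are negligible. It remains to integrate \eqref{molch} over $|(v,z,z')-P_s|\le\delta$ and $-K\le y\le L/h+K$.

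Fix $y$, take $\lam=\lam_s$, and write $(v,z,z')=P_s+\sqrt h\,\hat P$ with $\hat P=(\hat v,\hat z,\hat z')$. Define
\begin{align*}
\hat H_0(d\hat z)&=h^{1/2}e^{(y+W_0(\lam,s)-\lam z)/h}H_0(y;dz),\\
\hat H_1(d\hat z')&=h^{1/2}e^{(L/h-y-v+W_1(\lam,s)+\lam z')/h}H_1(y+v;dz').
\end{align*}
By Lemma \ref{l:mid} and \eqref{WWB}, the integral over $(v,z,z')$ is $h^{-1/2}e^{-L/h^2-k(s)/h}$ times
\begin{equation}\label{inner}
\iiint(c+o(1))\exp\Big(-\frac{D(v,z'-z)+\lam(z'-z)-B(\lam)}h\Big)\hat H_0(d\hat z)\,\hat H_1(d\hat z')\,d\hat v .
\end{equation}
By Lemma \ref{l:loop}, the fraction converges locally uniformly to the quadratic form $\frac12\nabla^2D$ at $(\hat v,\hat z'-\hat z)$.

Let $\Theta_0,\Theta_1$ now denote the values at $\lam_s$ and at the endpoints given by $P_s$. The formula for $\Theta_j$ shows that $\log(1+\Theta_j)$ is $C\log(1/h)$-Lipschitz in $\lam$ and $C$-Lipschitz in $y$. Apply Proposition \ref{p:hit} at $\lam+\tau\sqrt h$. For every real $\tau$ we get
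\[
\int e^{-\tau\hat z}\hat H_0(d\hat z)=c_0\,e^{-\Theta_0}e^{-W_0''\tau^2/2}+o(1).
\]
So, along any sequence on which $s,\Theta_0,\Theta_1$ have finite limits, $\hat H_0$ tends weakly to $c_0e^{-\Theta_0}$ times the centered Gaussian law of variance $-W_0''=1/J_0''$. For each $\hat v$ the same holds for $\hat H_1$, with the additional factor $e^{-v\partial_sW_1}$.

To pass to the limit in \eqref{inner}, consider the unit cube around a point $\hat P$. Apply Chebyshev's inequality to $\hat H_0$ and $\hat H_1$, with the parameters that maximize in $J_0(z)$ and $J_1(z')$. They differ from $\lam_s$ by $O(\sqrt h|\hat P|)$. Hence the cube contributes at most
\[
C_N(1+\Theta_0+\Theta_1)^{-N}\exp\Big(-\frac{E_s(v,z,z')-k(s)}h+C_N|\hat P|\Big)\le C_N(1+\Theta_0+\Theta_1)^{-N}e^{-c|\hat P|^2},
\]
by Lemma \ref{l:min}. This bound is summable, and it also covers the sequences with $\Theta_0+\Theta_1\to\infty$. Add the two signs of $x$. Then \eqref{inner} becomes, uniformly in $y$,
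\[
A(s)e^{-\Theta_0-\Theta_1}+o(1)(1+\Theta_0+\Theta_1)^{-N}.
\]
Here $A$ is given by convergent Gaussian integrals, so it is continuous and positive.

Note that $4\beta(s)/\rho_s=32/(3k(s))$. For $|s|\le h\log^2h$, the quantity $\Theta_0$ is therefore equivalent to the first term of $\Theta(s)$, with a suitable $b_0$. For larger $s$ both tend to $0$. The same holds at the other endpoint. So we may replace $\Theta_0+\Theta_1$ by $\Theta(s)$.

Finally integrate in $dy=ds/h$. Since $k$ is Lipschitz, for large $N$ we have
\[
\int_{-Kh}^{L+Kh}e^{-k/h}(1+\Theta)^{-N}ds\le C\int_{\{\Theta\le1\}}e^{-k/h}ds .
\]
So the $o(1)$ term gives a relative error $o(1)$. The same is true of the range $s\notin[0,L]$, where $\Theta\ge c/h$. The set $\{\Theta\le1\}$ omits from $[0,L]$ only two end intervals of length $O(h\log(1/h))$. Hence the integral in \eqref{res} is at least $h^Ne^{-k_*/h}$, and negligible terms can be dropped. Now use \eqref{scale} and Lemma \ref{l:red}.
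\end{proof}

\subsection{From the resolvent to the heat kernel}\label{s:taub}
We return to $M$, and omit the points $q_0,q_1$ from the notation. The resolvent determines averages of $p_t$ over time intervals of length $t^{3/2}$. Holomorphy in $t$ gives regularity on exactly this scale.

\begin{lemma}\label{l:taub}
Suppose that $R_m\sim\Lambda(m)e^{-Lm-k_*\sqrt m}$, where $\Lambda>0$ and $|m\Lambda'/\Lambda|\le m^{1/4}$ for large $m$. Put $\kappa_*=k_*\sqrt{L/2}$. Then
\[
p_t\sim C_*\,t^{-3/2}\Lambda(L/2t)\,e^{-L^2/4t-\kappa_*/\sqrt t},\qquad C_*=\frac L{2\sqrt\pi}e^{-\kappa_*^2/4L^2}.
\]
\end{lemma}

\begin{proof}
For small $\eps>0$ put $m_0=L/(2\eps^2)$ and $t=\eps^2(1+\eps u)$, and define
\[
f_\eps(u)=t^{3/2}e^{L^2/4t+\kappa_*/\sqrt t}\,p_t/\Lambda(m_0).
\]
We must show that $f_\eps(0)\to C_*$.

The probability measure $e^{-m_0^2t}p_t\,dt/R_{m_0}$ has, in the variable $u$, the density
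\[
(1+o(1))f_\eps(u)e^{-L^2u^2/4+\kappa_*u/2},
\]
with $o(1)$ locally uniform. Its Laplace transform at $\tau\in\R$ is $e^{\tau/\eps}R_m/R_{m_0}$, where $m^2=m_0^2+\tau\eps^{-3}$. By hypothesis this tends to $e^{(\tau^2-\kappa_*\tau)/L^2}$. The continuity theorem shows that $f_\eps(u)\,du\to C_*\,du$ vaguely. In particular $\int_{-1}^1f_\eps$ is bounded. Apply this bound with other values of $\eps$, and use the hypothesis on $\Lambda$. For every unit interval $\mathcal I\subset[-\frac1{2\eps},\frac1{2\eps}]$ we get
\begin{equation}\label{unit}
\int_{\mathcal I}f_\eps(u)e^{-C\sqrt\eps|u|}\,du\le C .
\end{equation}

Next we bound $p_t$ for complex $t$, using the wave equation as in \cite{Sik}. By the on-diagonal bound in (R1), the spectral measure of $\sqrt{-\Delta}$ at $(q_0,q_1)$ is tempered. So the wave kernel is a tempered distribution in the time variable $r$. By (R4) it is supported in $|r|\ge L$. The heat kernel is its value on $(4\pi t)^{-1/2}e^{-r^2/4t}$. Cutting off this function to $|r|\ge L-|t|$ gives
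\[
|p_t|\le C|t|^{-N}\big|e^{-L^2/4t}\big|\qquad\text{for small }|t|,\ |\arg t|\le\pi/4 .
\]
Thus $f_\eps$ is holomorphic on $|u|\le1/(2\eps)$, and $\log|f_\eps|\le C/\eps$ there.

Let $|u|=1$ with $u\notin\R$. Bound the subharmonic function $\log|f_\eps|$ at $u$ by its boundary values on the half-disc of radius $1/(2\eps)$ that contains $u$. The semicircle has harmonic measure $O(\eps)$, so it contributes $O(1)$. On the diameter, the harmonic measure is dominated by the Poisson kernel of the half-plane. The logarithm of the weight in \eqref{unit} contributes $O(\sqrt\eps\log(1/\eps))$. Jensen's inequality and \eqref{unit} then give $|f_\eps(u)|\le C/|\operatorname{Im}u|$.

Hence $(u^2-1)f_\eps(u)$ is uniformly bounded on the unit circle, and so on the unit disc. The functions $f_\eps$ form a normal family in the open disc. Every limit equals $C_*$ on $(-1,1)$, by the vague convergence.
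\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Proposition \ref{p:res} gives the hypothesis on $R_m$ in Lemma \ref{l:taub}, with
\[
\Lambda(m)=m^{9/4}\int_0^LAe^{-\varphi}\,ds,\qquad\varphi=\sqrt m\,(k-k_*)+\Theta\ge0,\qquad h=m^{-1/2}.
\]
Differentiation gives $|m\partial_m\varphi|\le C(1+\varphi)\log m$. The integral is at least $m^{-N}$, so the mean of $\varphi$ for the weight $Ae^{-\varphi}$ is $O(\log m)$. Thus $m\Lambda'/\Lambda=O(\log^2m)$, and the lemma applies. Substitute $h=\sqrt{2t/L}$ and note that $\kappa=k\sqrt{L/2}$. After multiplying $A,b_0,b_1$ by constants we obtain the theorem.
\end{proof}

\section{The exponents}\label{s:exp}

\subsection{Proof of Theorem \ref{t-heat}}
We evaluate the integral in Theorem \ref{t-main}. The minimum of $\kappa$ is $\kappa_*=\sqrt{8LI/(3\beta_*)}$. The terms containing $b_0$ and $b_1$ matter only within distance $O(\sqrt t\log(1/t))$ of the endpoints.

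If $\beta$ is constant, the integral is equivalent to $e^{-\kappa_*/\sqrt t}\int A$. This proves (i).

Otherwise $\beta-\beta_*$ has finitely many zeros. A zero of order $j\ge2$ contributes $(c+o(1))\,t^{1/2j}e^{-\kappa_*/\sqrt t}$ by Laplace's method. This remains true at an endpoint, because $t^{1/2j}\gg\sqrt t\log(1/t)$.

Suppose that $s=0$ is a simple zero, and put $\sigma=\kappa'(0)/\omega_0>0$. The substitution $r=b_0t^{-1/2}e^{-\omega_0s/\sqrt t}$ shows that its contribution is equivalent to
\[
A(0)\,e^{-\kappa_*/\sqrt t}\,\frac{\sqrt t}{\omega_0}\Big(\frac{\sqrt t}{b_0}\Big)^{\sigma}\int_0^\infty r^{\sigma-1}e^{-r}\,dr .
\]
Indeed only $s\le\sqrt t\log^2t$ matters, and there $s^2/\sqrt t\to0$. Finally,
\[
\frac\sigma2=\frac{3\kappa(0)\kappa'(0)}{32L}=\frac{I\,|\beta'(0)|}{8\beta_*^2}.
\]
The endpoint $s=L$ is symmetric. All contributions are positive, so the largest one determines $\alpha$. This proves (ii) and (iii).\qed

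\subsection{Proof of Corollary \ref{c-ex}}
All three structures are complete. For \eqref{flat} and in (b) we have $\dot y=u_2$, so the segment of the $y$-axis is the unique minimizer for every $L$. For the remaining frame, uniqueness for small $L$ and strict abnormality are proved in \cite{LS}. In each case the abnormal covector is a constant multiple of $dz$. In (a) the function $\beta$ is constant. In (b) we may take $\beta(s)=e^s$, so that $I|\beta'(L)|/\beta_*^2=1-e^{-L}$.\qed

\section{What the quartic oscillator predicts}\label{s:osc}

We end with a formal check of Corollary \ref{c-ex}(a) for the frame \eqref{flat}. It is not used in any proof. By homogeneity,
\[
p_t(0,(0,L,0))=t^{-5/2}p_1\big(0,(0,L/\sqrt t,0)\big),
\]
so take $t=1$ and $L\to\infty$. Move the Fourier variables so that $\partial_y$ becomes $-L/2$ and $\partial_z$ becomes $\lam>0$. This produces the factor $e^{-L^2/4}$ and the unstable oscillator
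\[
-\partial_x^2+L\lam x^2-\lam^2x^4 .
\]
For $\lam$ of order $L$, its lowest resonance has real part $\sqrt{L\lam}+O(1)$. By the Bender--Wu formula \cite{BW}, its imaginary part has size $L^{3/2}\exp(-\frac23L^{3/2}\lam^{-1/2})$. At $z=0$ the real parts of the integrals along the two sides of the positive $\lam$-axis cancel. What remains has the exponent
\[
\min_{\lam>0}\Big(\sqrt{L\lam}+\tfrac23L^{3/2}\lam^{-1/2}\Big)=L\sqrt{8/3}.
\]
The square of the normalized ground state at $x=0$ contributes $L^{1/2}$, and so does the width of the $\lam$-integral. The prefactor is therefore $L^{5/2}$. Rescaling turns it into $t^{-15/4}$, in agreement with Corollary \ref{c-ex}(a).

\end{document}
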